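\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathrm{E}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Grow}{{\tt Grow}}
\newcommand{\Shrink}{{\tt Shrink}}

\title{Minimum Cuts in Linear Work and Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized CRCW PRAM algorithm that finds a minimum cut of a
weighted undirected graph with $n$ vertices and $m$ edges in $O(\log n)$
time and $O(m)$ work, with any desired constant probability of success.
The work is optimal, and the time equals the best known for testing
whether a graph is connected. Repetition gives a minimum cut with high
probability in $O(\log n)$ time and $O(m\log n)$ work. The previous
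bounds for general graphs were $O(\log^3 n)$ time and $O(m\log^2 n)$
work. The algorithm draws one tree from a good tree packing without
building the packing, turns the tree into an order of the vertices, and
finds the best interval in that order.
\end{abstract}

\section{Introduction}

Karger~\cite{Kar00} showed that a minimum cut of a weighted graph can be
found with constant probability in $O(m\log^2 n+n\log^3 n)$ time, and
with high probability in $O(m\log^3 n)$ time. He asked whether the
logarithmic factors could be removed, and whether the algorithm could be
parallelized. Both questions have seen much progress. Recent preprints
bring the sequential time down to linear. The best parallel algorithm for
general graphs, however, still uses $O(m\log^2 n)$ work and $O(\log^3 n)$
time.

Here we answer the two questions together. If a constant probability of
error is allowed, then a minimum cut can be found within the best bounds
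known for a spanning tree, in both work and parallel time, at every edge
density.

\subsection{The Problem}

The input is a connected undirected graph $G$ with $n$ vertices, $m$ edges
and no parallel edges. Each edge $e$ has a positive integer weight $w_e$.
A \emph{cut} splits the vertices into two nonempty sides, and its
\emph{value} is the total weight of the edges between the sides. We seek a
cut of the least value, and we call this value $c$.

We use the randomized CRCW PRAM. When several processors write to one
cell, an arbitrary one succeeds. A word is long enough to hold a weight or
a vertex name. The usual arithmetic operations on words have unit cost,
and so does drawing a uniformly random integer from a given range. The
\emph{work} of an algorithm is its total number of operations.

\subsection{Past Work}

Karger's algorithm packs spanning trees so that a minimum cut crosses one
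of them at most twice, and then searches the cuts of this form.
Gawrychowski, Mozes and Weimann~\cite{GMW20} improved its running time to
$O(m\log^2 n)$. Mukhopadhyay and Nanongkai~\cite{MN20} found a Monge
property in the search, which gives better bounds on dense graphs (see
also~\cite{GMW21}). Henzinger, Li, Rao and Wang~\cite{HLRW24} gave a
deterministic near-linear algorithm. Gholami and Hajiaghayi~\cite{GH26}
obtained constant success probability in $m2^{O(\log^* n)}$ time, and the
current title of their preprint announces linear time. Another
preprint~\cite{NM26} announces a deterministic linear-time algorithm. We
use no result of these two preprints.

In parallel, Karger~\cite{Kar00} obtained $O(\log^3 n)$ time with
$O(n^2\log n)$ work. Geissmann and Gianinazzi~\cite{GG18} reduced the work
to $O(m\log^4 n)$, and Anderson and Blelloch~\cite{AB21} reduced it to
$O(m\log^2 n)$. L\'opez-Mart\'inez, Mukhopadhyay and
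Nanongkai~\cite{LMN21} reached $O(m\log n)$ work when
$m\ge n^{1+\epsilon}$. All of these algorithms take $O(\log^3 n)$ time and
succeed with high probability. Their machine models differ somewhat from
ours: for example, \cite{GG18} avoids concurrent writes, and \cite{AB21}
charges for each random bit.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Let $n^{-O(1)}\le\delta\le 1/2$. A minimum cut of a weighted undirected
graph can be found with probability at least $1-\delta$ in $O(\log n)$
time and $O(m\log(1/\delta))$ work on a randomized CRCW PRAM.
\end{theorem}

The two extreme cases are the following.
\begin{itemize}
\item For constant $\delta$ the work is $O(m)$, which is optimal. A
  smaller time bound would give a smaller time bound for graph
  connectivity, where no $o(\log n)$-time algorithm with polynomially many
  processors is known.
\item With high probability, the work is $O(m\log n)$. This improves
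  on~\cite{AB21} by a factor of $\log n$ in work and $\log^2 n$ in time.
\end{itemize}
We do not obtain linear work and high probability at once. In particular,
on a single processor our algorithm does not improve on the bound
announced in~\cite{NM26}. What is new is that linear work is compatible
with logarithmic time.

\subsection{Our Methods}

\begin{definition}
A cut \emph{$2$-respects} a spanning tree if at most two tree edges cross
it~\cite{Kar00}. A cut \emph{respects} a linear order of the vertices if
the side that omits the first vertex is an interval of the order.
\end{definition}

Suppose a random spanning tree contains each edge $e$ with probability
little more than $2w_e/c$. By Markov's inequality, a fixed minimum cut
then $2$-respects the tree with constant probability. Most of the paper is
about drawing such a tree.

In Section~\ref{sec:grow} we let $O(k)$ forests compete for one supply of
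random edges. After $O(k)$ rounds of constant time, a typical forest has
about $e^{-k}n$ components. This is a parallel relative of Karger's greedy
packing of a random sample~\cite{Kar98}. With $k=\Theta(\log n)$ it gives
a spanning tree in logarithmic time, but with too much work.

To save work we begin with a constant $k$, contract the forest, and
continue with a larger $k$ on the smaller graph. Gholami and
Hajiaghayi~\cite{GH26} also complete a partial forest on its quotient. The
danger is that an edge which survives many contractions has many chances
to be chosen. In Section~\ref{sec:shrink} we show how to make the chance
of choosing an edge at most roughly proportional to the chance that it
disappears, so that the probabilities telescope.
Section~\ref{sec:local} uses this to reduce the number of vertices to
$m/\log^{80} n$ in linear work, and Section~\ref{sec:tree} completes the
tree.

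In Section~\ref{sec:order} we add random edges to the tree, repair the
parities of the degrees, and follow an Euler tour. With constant
probability the minimum cut respects the resulting order. (Vertex orders
also play a role in~\cite{NM26}, and \cite{GH26} makes use of the two-edge
cuts of an auxiliary graph.) Finally, Section~\ref{sec:interval} finds the
smallest cut that respects a given order. Only this last step needs the
exact weights.

\section{Parallel Tools}\label{sec:tools}

We assume that $m$ exceeds a suitable constant. We write
$L=\lceil\log_2 m\rceil$, and we write $\tau$ for any quantity of the form
$(\log\log n)^{O(1)}$. Until the end of Section~\ref{sec:interval}, work
bounds are expectations, and we disregard the event, of probability
$o(1)$, that one of the subroutines below fails.

Contracting a partition of the vertices keeps parallel edges. An edge
inside a class becomes a \emph{loop}, and is not counted as an edge of the
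contracted graph. The \emph{deficiency} $\df(F)$ of an edge set $F$ is the
number of its connected components, isolated vertices included, minus one.

\subsection{Subroutines}

We use the following known results.
\begin{enumerate}
\item[(P1)] On inputs of size $O(m)$, these tasks take $O(\log n)$ time and
  $O(m)$ work with high probability: prefix sums, list ranking, preorder
  numbering and subtree sums~\cite{KR90}; sorting integers of magnitude
  $O(m)$~\cite{RR89}; and finding connected components or a maximum
  spanning forest~\cite{CKT96,PR02}.
\item[(P2)] On $N$ items, these tasks take $O(\log^* N)$ time and linear
  work with high probability~\cite{BH95,GMV91}: giving each item a
  requested number of cells or processors, with a constant factor of
  waste (in particular, compacting an array); and linking items with
  integer keys of magnitude $O(N)$ into a sorted list.
\item[(P3)] If the word length is at least $\log^3 N$, then $N$ integers
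  can be sorted in $O(\log N)$ expected time and $O(N)$ expected
  work~\cite{AHNR98}.
\end{enumerate}
We combine simultaneous calls to (P2) and pad each call to size at least
$\sqrt m$. There are only $\tau$ calls, so the padding is negligible. We
use (P2) without comment to allocate processors and to discard items.

\begin{lemma}\label{lem:sums}
\begin{enumerate}
\item Suppose that $N=O(m)$ numbers carry keys of magnitude $O(N)$, and
  that no key occurs more than $s$ times. The sum for every key can be
  found in $O(\log s)+\tau$ time and $O(N)$ work.
\item Lists of integers, each of length $\log^{O(1)}n$ and of total length
  $O(m)$, can all be sorted in time $\tau$ and $O(m)$ work.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Use (P2) to form one list per key. In each of $O(\log L)$ rounds, let
every item flip a coin, and let an item with heads absorb its successor if
the successor has tails. Discard the finished lists. The expected number
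of items falls geometrically to $O(N/L)$. Finish with $O(\log s)$ rounds of
pointer jumping.

(2) Run (P3) on each list, stopping at four times its expected time or
work. An attempt succeeds with probability at least $1/2$. Retry the
failures $\log L$ times, and sort the lists that remain by comparisons.
\end{proof}

\subsection{Sampling}

We view each edge as two opposite \emph{arcs}, both of its weight.

\begin{definition}
A \emph{sample of rate $\rho$} is a sequence of independent, identically
distributed \emph{draws}. Each draw is an arc or a blank, and the expected
number of draws equal to a given arc of weight $w$ is $\rho w$.
\end{definition}

The next lemma gives two forms of the sampling lemma of Karger, Klein and
Tarjan~\cite{KKT95}.

\begin{lemma}\label{lem:sample}
Choose random edges in a graph with $h$ vertices. Let $X$ be the set of
edges that join different components of the chosen subgraph.
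\begin{enumerate}
\item If each edge $e$ is chosen independently with probability $p_e$,
  then $\E[\sum_{e\in X}p_e]\le h-1$.
\item If the chosen edges are a sample of rate $\rho$, then
  $2\rho\,\E[w(X)]\le h-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reveal the choices one at a time. At most $h-1$ of them merge two
components. In (1), an edge that joins different components when its turn
comes causes a merge with probability $p_e$, and every edge of $X$ is such
an edge. In (2), with $N$ draws, a draw causes a merge with probability
$2\rho/N$ times the current weight between components. This weight is
never less than $w(X)$.
\end{proof}

\subsection{Approximate components}

We can afford only a constant number of exact connectivity computations.
Elsewhere we allow a few components to be united by mistake. A
\emph{coarsening} of an edge set is a partition whose classes are unions
of its components. Its \emph{defect} is the number of components minus the
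number of classes.

\begin{lemma}\label{lem:approx}
Let $K=\log^{O(1)}n$. Given a graph with $N$ vertices and edges in total,
a coarsening of expected defect at most $N/K$ can be found in time $\tau$
and $O(N)$ work.
\end{lemma}
\begin{proof}
We truncate the recursion of~\cite{KKT95,CKT96}. In a \emph{mating round},
each vertex flips a coin, and each vertex with heads is contracted into a
neighbor with tails, if it has one. A round takes constant time and
multiplies the expected number of non-isolated vertices by at most $3/4$.

A call performs eight mating rounds and sets the isolated vertices aside.
It chooses each edge with probability $1/2$, recurses on the chosen edges,
and contracts the result. It then recurses on the edges that are not
loops. A call at depth $D=\lceil\log_2\log_2K\rceil$ does not recurse. It
performs $3\lceil\log_2K\rceil$ mating rounds and unites all vertices that
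are still not isolated.

Let $n_d$ and $m_d$ be the expected total numbers of vertices and edges in
the calls at depth $d$. Since $(3/4)^8<1/8$, we have $n_{d+1}\le n_d/4$.
Lemma~\ref{lem:sample}(1) gives $m_{d+1}\le m_d/2+n_d/4$, as mistaken
unions only create more loops. So $n_d+m_d\le N/2^d$, and the work is
$O(N)$, including that at depth $D$. There are $O(\log K)$ calls, so the
time is $\tau$. The defect is at most the number of vertices united at
depth $D$, whose expectation is at most $n_D/K$.
\end{proof}

\section{Growing Forests}\label{sec:grow}

Our basic procedure draws a forest in which no edge is too likely.

\begin{lemma}\label{lem:grow}
Let $H$ have $h$ vertices, let $\kappa>0$, and let $k\ge1$ be an integer.
Given $O(k)$ samples of rate $1/(100\kappa)$ with $N$ draws each,
procedure $\Grow(H,\kappa,k)$ finds a forest $F$ in $O(k)$ time and
$O(k^3(h+N))$ work such that:
\begin{enumerate}
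\item $\Pr[e\in F]\le 2.1\,w_e/\kappa$ for every edge $e$;
\item if every cut of $H$ has value at least $\kappa$, then
  $\E[\df(F)]\le e^{-k}(h-1)$.
\end{enumerate}
\end{lemma}

The procedure keeps $t=5000k$ forests $F_1,\dots,F_t$, initially empty. It
performs $105t$ rounds and then returns a uniformly random one of the
forests. Each round uses one fresh sample, shared by all the forests.
\begin{enumerate}
\item Each tree of each forest picks an arbitrary draw that leaves it, if
  there is one. The tree of the same forest which this draw enters is its
  \emph{target}.
\item Each tree flips a coin. A tree \emph{proposes} its pick if no draw
  enters the tree from outside, or if it has heads and its target has
  tails.
\item Each proposed draw is added to the lowest-numbered forest in which
  it was proposed.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
Consider the proposals in one forest. A target has an entering draw, so if
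it proposes, it has heads and its own target has tails. That second target
cannot propose. Thus the proposals form no cycle and no directed path of
more than two arcs. So each $F_i$ remains a forest, and a table giving the
tree of each vertex can be updated in constant time. Step~1 is a
concurrent write. Step~3 takes constant time with one processor for each
draw and each pair of forests. This gives the time and work bounds.

Over all rounds, the expected number of draws of the two arcs of $e$ is
$105t\cdot2w_e/(100\kappa)$. Each draw joins at most one of the $t$
forests. This proves (1).

For (2), let $C$ be a tree that does not span $H$, and let $x$ be the
expected number of draws leaving $C$ in a round. Then $x\ge0.01$, and the
expected number entering $C$ is also $x$. The probability that exactly one
draw leaves $C$ and none enters is
\[
x(1-2x/N)^{N-1}\ge x(1-2x),
\]
and in this case $C$ proposes. Because of the coins, $C$ also proposes
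with probability at least $(1-e^{-x})/4$. Use the first bound for
$x\le0.05$ and the second for $x>0.05$. In both cases $C$ proposes with
probability at least $p=0.0098$.

Put $D_i=\df(F_1)+\dots+\df(F_i)$ and $D_0=0$. The draws proposed in $F_i$
are distinct, and their expected number is at least $p(D_i-D_{i-1})$. Each
of them is added to one of $F_1,\dots,F_i$, and so lowers $D_i$ by one.
The value $D_i'$ after the round therefore satisfies
\[
\E[D_i']\le(1-p)D_i+pD_{i-1}.
\]
By induction on $s$, after $s$ rounds we have
\[
\E[D_i]\le t(h-1)\,0.99^{-i}\,(1-p/100)^s .
\]
For $i=t$ and $s=105t$, the product of the last two factors is at most
$\exp(0.01006t-0.01029t)\le e^{-k}$. Dividing by $t$ proves (2).
\end{proof}

\section{Paying for an Edge Only Once}\label{sec:shrink}

Suppose we have a randomized \emph{source} of edge sets, such as \Grow. We
would like to contract one of its sets while avoiding the edges that will
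survive the contraction. We cannot know these edges beforehand, so we
learn them from trial runs.

Procedure \Shrink\ takes a graph, a source, a rate $\rho$ and an integer
$q$. It sets $U_0=\emptyset$ and does the following for $i=1,\dots,q$.
\begin{enumerate}
\item Obtain a set $F_i$ from the source and a fresh sample $Z_i$ of rate
  $\rho$. Let $A_i=(F_i\cup Z_i)\setminus U_{i-1}$.
\item Find a coarsening $P_i$ of $A_i$. Let $U_i$ consist of $U_{i-1}$ and
  all edges between classes of $P_i$.
\end{enumerate}
It returns $(A,P)=(A_i,P_i)$ for a uniformly random $i$. The sets $U_i$
are never listed. We test an edge for membership by looking up its ends in
$P_1,\dots,P_i$.

\begin{lemma}\label{lem:shrink}
Suppose that each call to the source, given the past, returns each edge
$e$ with probability at most $\beta w_e$.
\begin{enumerate}
\item For every edge $e$,
\[
\Pr[e\in A]\le(\beta+2\rho)\,w_e
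 \left(\Pr[e\text{ lies inside a class of }P]+1/q\right).
\]
\item Suppose also that each call, given the past, returns a set of
  expected deficiency at most $r$. Let $W$ be the weight of the edges
  between classes of $P$. Then $\E[|P|-1]$ and $\beta\,\E[W]$ are both at
  most $r(1+\beta/(2\rho))^q$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Pr[e\in A_i]\le(\beta+2\rho)w_e\Pr[e\notin U_{i-1}]$. Moreover
\[
\frac1q\sum_{i=1}^q\Pr[e\notin U_{i-1}]
\le\frac1q+\frac1q\sum_{i=1}^q\Pr[e\notin U_i],
\]
and an edge outside $U_i$ lies inside a class of $P_i$. This proves (1).

For (2), put $r_i=r+\beta\,\E[w(U_i)]$. Deleting an edge raises the
deficiency by at most one, so
\[
\E[|P_i|-1]\le\E[\df(F_i\setminus U_{i-1})]\le r_{i-1}.
\]
Now delete $U_{i-1}$ from the graph, contract $F_i\setminus U_{i-1}$, and
apply Lemma~\ref{lem:sample}(2) to $Z_i$. We get
$\E[w(U_i\setminus U_{i-1})]\le r_{i-1}/(2\rho)$. Hence
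$r_i\le(1+\beta/(2\rho))r_{i-1}$, and both bounds follow from $r_0=r$.
\end{proof}

\section{Few Components in Linear Work}\label{sec:local}

In Sections~\ref{sec:local}--\ref{sec:order} we assume that all weights
are at most $m^3$ and that $c\ge m^2$. Section~\ref{sec:finish} arranges
this by rounding. Our aim in the present section is the next lemma. Its
algorithm is not told the value of $c$.

\begin{lemma}\label{lem:local}
Let $K=\log^{O(1)}n$. In $O(\log n)$ time and $O(m)$ work we can find an
edge set $F$ and a number $\hat\kappa$ such that:
\begin{enumerate}
\item $\E[\df(F)]=O(m/K)$;
\item $\Pr[e\in F\text{ and }\hat\kappa\ge z]\le2.2\,w_e/z$ for every edge
  $e$ and every $z>0$;
\item $\Pr[\hat\kappa<0.99c]\le2^{-100}$.
\end{enumerate}
\end{lemma}

\subsection{A starting scale}

Find a maximum spanning tree $T_0$, and let $\nu(x)$ be the number of its
edges of weight less than $x$. Let $u$ be the minimum of
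$\lfloor2m\theta/\nu(\theta)\rfloor$ over the powers of two $\theta$ with
$\nu(\theta)>0$. We compute $u$ after sorting the edges by
$\lfloor\log_2w_e\rfloor$.

\begin{lemma}\label{lem:scale}
We have $u\ge c$, and $\nu(x)\le4mx/u$ for all $x>0$.
\end{lemma}
\begin{proof}
Deleting the edges lighter than $\theta$ splits $T_0$ into $\nu(\theta)+1$
parts. Every edge of $G$ between two parts is lighter than $\theta$, so
$(\nu(\theta)+1)c\le2m\theta$. This proves the first claim. For the
second, round $x$ up to a power of two.
\end{proof}

\subsection{The algorithm}

We maintain an edge set $F$, a contraction $H$ of $G$, a \emph{level} $j$
and a \emph{scale} $\kappa$. Initially $F=\emptyset$, $H=G$, $j=200$ and
$\kappa=u$. Put
\[
h_j=m\,2^{200^3-j^3}.
\]
The graph $H$ will always have at most $h_j+1$ vertices. While $h_j>m/K$,
we perform the following \emph{step}, with $q=j^2$. All coarsenings come
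from Lemma~\ref{lem:approx}.
\begin{enumerate}
\item[(a)] Let $\theta$ be the largest power of two not exceeding
  $\kappa/2^j$. An edge is \emph{awake} if $w_e\ge\theta$, and
  \emph{asleep} otherwise. Choose each awake edge of $H$ independently
  with probability $\min(1,w_e/(q\kappa))$. Add the chosen edges to $F$
  and contract a coarsening of them.
\item[(b)] Run \Shrink\ on $H$ with source $\Grow(H,\kappa,9j^2)$, rate
  $1/(100\kappa)$ and parameter $q$. Add $A$ to $F$ and contract $P$.
\item[(c)] If $H$ has at most $h_{j+1}+1$ vertices, the step
  \emph{succeeds} and we increase $j$ by one. Otherwise it \emph{fails}
  and we replace $\kappa$ by $\lceil0.99\kappa\rceil$.
\end{enumerate}
We return $F$, and the final scale as $\hat\kappa$.

After (a), every edge of weight at least $q\kappa$ is a loop. So $H$ has
at most $\nu(q\kappa)+1$ vertices. By Lemma~\ref{lem:scale}, the step can
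fail only if $\kappa>u/(4j^22^{(j+1)^3})$. Every level that we reach has
$j^3=O(\log\log n)$. Hence $\kappa$ stays above $m$, and each failure
multiplies it by at most $0.995$. It follows that there are $O(j^3)$ steps
at levels up to $j$, and $O(\log\log n)$ steps in all.

\subsection{The probabilities}

We prove claims (2) and (3) of Lemma~\ref{lem:local}. In part (b),
Lemma~\ref{lem:shrink} applies with $\beta=2.1/\kappa$ and
$2\rho=0.02/\kappa$. Condition on the past at the start of a step, and
suppose that $e$ is not yet a loop. The probability that the step adds $e$
to $F$ is at most
\[
\frac{w_e}{\kappa}
\left(2.12\,\Pr[e\text{ becomes a loop in this step}]+\frac{3.12}{j^2}\right).
\]
Sum this over the steps with $\kappa\ge z$ and take expectations. An edge
becomes a loop only once, so the first terms contribute at most
$2.12\,w_e/z$. There is at most one successful step at each level, and the
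scales of the failing steps decrease geometrically. So the second terms
contribute at most
\[
\frac{3.12\,w_e}{z}\Biggl(\sum_{j\ge200}\frac1{j^2}
 +\frac1{200^2}\sum_{i\ge0}0.995^i\Biggr)<\frac{0.04\,w_e}{z}.
\]
This proves (2).

Now consider a step with $\kappa\le c$. Contraction does not lower the
minimum cut, so Lemmas~\ref{lem:grow}(2) and~\ref{lem:shrink}(2) apply.
By Markov's inequality, the step fails with probability at most
\[
\frac{h_j\,e^{-9j^2}\,106^{j^2}}{h_{j+1}}
\le\left(\frac{16\cdot106}{e^9}\right)^{j^2}\le2^{-j}.
\]
Since $u\ge c$, we can have $\hat\kappa<0.99c$ only if such a step fails.
Up to and including the first such failure, there is at most one step with
$\kappa\le c$ at each level. Summing over $j\ge200$ proves (3).

\subsection{The implementation}

A step cannot afford to look at every edge, or even at every vertex of
$G$. Call a quantity that belongs to a step of level $j$ \emph{small} if
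its expectation is at most $j^{O(1)}\cdot O(m/2^j+m/L)$. By the bounds on
the number of steps, a small quantity sums to $O(m)$ over the whole
algorithm. The number of vertices of $H$ is small.

\paragraph{Awake edges.}
We keep an array of the awake edges that are not loops. The threshold
$\theta$ never increases, so each edge is inserted at most once, from the
list of edges sorted by $\lfloor\log_2w_e\rfloor$. We discard the loops
after part (a). Every awake edge is chosen there with probability at least
$1/(q2^{j+1})$. By Lemma~\ref{lem:sample}(1), the expected number that
remain is at most $q2^{j+1}h_j$, which is small. Each of them has weight
less than $q\kappa$.

\paragraph{Finding the class of a vertex.}
We need to map a vertex of $G$ to its vertex of $H$ in constant time. We
use bit masks, as in~\cite{GT85}. List the vertices in a preorder of
$T_0$, and cut the list into \emph{pages} of $\lfloor L/2\rfloor$
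vertices. A \emph{run} is a maximal interval of a page whose vertices all
map to the same vertex of $H$. We store that vertex at the first position
of the run. We also keep a list of the runs, and for each page a bit mask
of the positions at which runs start. A query is then a table lookup.

After a contraction we relabel the runs, and discard each run whose label
equals that of the preceding run on its page. We rebuild the masks with
Lemma~\ref{lem:sums}(1), summing one power of two for each run. The work
is proportional to the old number of runs, which is $n$ the first time.

After part (a) of any step, the number of runs is small. To see this, join
consecutive vertices of the preorder by paths of $T_0$. These paths use
each edge at most twice. So the number of runs is at most the number of
pages plus twice the number of edges of $T_0$ that are not loops. The
awake ones among these edges are in our array. The number of sleeping ones
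is at most $\nu(\theta)\le4m/2^j$, because $\kappa\le u$.

\paragraph{Drawing samples.}
Let $a$ be the length of the array after part (a). Imagine a line of
integer points, divided into a slot of length $q\kappa$ for each of the
$2a$ arcs of the array and a slot of length $\theta$ for each of the $2m$
arcs of $G$. Pad the line to a length $W$ divisible by $100\kappa$. A draw
picks a uniformly random point. It returns the arc that owns the slot if
three conditions hold: the arc is not a loop, the point is among the first
$w_e$ points of the slot, and, for a slot of the second kind, the edge is
asleep. Otherwise it returns a blank.

A draw takes constant time and returns each arc of $H$ with probability
exactly $w_e/W$. So $W/(100\kappa)=O(qa+m/2^j+1)$ draws form a sample of
the required rate. This number is small.

\medskip
A step makes $j^{O(1)}$ uses of Lemmas~\ref{lem:approx}
and~\ref{lem:grow}, so it takes time $\tau$. Apart from $O(1)$ for each
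newly awake edge, its work is small. The total work is therefore $O(m)$,
and the time is dominated by the $O(\log n)$ for finding $T_0$, numbering
it and sorting the edges.

Finally, $\df(F)$ is at most the final number of vertices of $H$ plus the
total defect of the contracted coarsenings. The former is at most $m/K+1$.
The latter has expectation $O(m/K)$, because the inputs to
Lemma~\ref{lem:approx} have expected total size $O(m)$. This proves claim
(1) and completes the proof of Lemma~\ref{lem:local}.

\section{Finding a Good Tree}\label{sec:tree}

\begin{lemma}\label{lem:tree}
Fix a cut $S$ of value at most $1.01c$. With probability $\Omega(1)$, we
can find in $O(\log n)$ time and $O(m)$ work a spanning tree $T$ and a
number $\kappa$ such that $S$ $2$-respects $T$ and
$0.99c\le\kappa\le c$.
\end{lemma}

The proof has three parts: a rough estimate of $c$, one more contraction,
and a final use of \Grow.

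\subsection{A rough estimate}

Give each edge the key $w_e2^g$, where $g$ is the number of leading zeros
among $4L$ fresh random bits. For $x\le m^4$, the probability that the key
is at least $x$ is at least $\min(1,w_e/(2x))$. For every $x$ it is at
most $w_e/x$. Let $z$ be the least key in a maximum spanning tree for the
keys.

If $z\ge cL$, then some edge of a fixed minimum cut has key at least $cL$.
This has probability at most $1/L$. If $z<c/L^2$, then some cut has only
keys below $c/L^2$. For a cut of value $\alpha c$ this has probability at
most $\exp(-\alpha L^2/2)$. There are $O(n^{2\alpha})$ cuts of value at
most $\alpha c$~\cite{KS96}, so the total probability is $o(1)$. We may
therefore assume that $\ell=zL^2$ satisfies
\[
c\le\ell\le cL^3 .
\]
We lower every weight above $2\ell$ to $2\ell$. This changes neither $c$
nor the value of $S$.

\subsection{Contraction}

Run \Shrink\ on $G$ with $q=20$ and $\rho=1/(10^4\ell)$. The source is
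Lemma~\ref{lem:local} with $K=L^{80}$, and each $P_i$ consists of the
exact components of $A_i$. With slots of length $2\ell$, a sample needs
$O(m)$ draws. So this takes $O(\log n)$ time and $O(m)$ work. Let $(A,P)$
be the result, and let $H$ be $G$ with $P$ contracted.

For the analysis, imagine that each call to the source is repeated until
it returns $\hat\kappa\ge0.99c$. This changes the outcome with probability
at most $20\cdot2^{-100}$, and it multiplies the bounds of
Lemma~\ref{lem:local} by at most $1/(1-2^{-100})$. Thus
Lemma~\ref{lem:shrink} applies with $\beta=2.25/c$ and $r=O(m/L^{80})$.
Since $\beta/\rho=O(L^3)$, the bound in its second part is $O(m/L^{20})$.
With probability $1-o(1)$, then, $H$ has at most $m/L^{19}$ vertices and
total weight at most $cm/L^{19}$.

It follows that for every $\kappa\ge c/L^5$ we can run
$\Grow(H,\kappa,2L)$ in $O(\log n)$ time and $O(m/L)$ work. Indeed, list
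the arcs of $H$ once, give each a slot whose length is its weight, and
make draws by binary search. A sample then has $O(m/L^{14})$ draws, and
all the samples can be drawn in advance. If $\kappa\le c$, the result
spans $H$ with probability $1-o(1)$, by Lemma~\ref{lem:grow}(2).

\subsection{Completion}

Make one \emph{trial} run of $\Grow(H,\kappa,2L)$ for each power of two
$\kappa$ between $\ell/L^4$ and $\ell$, all in parallel. Let $\kappa^*$ be
the largest value whose trial returns a spanning tree of $H$. Let $\hat c$
be the minimum of $\kappa^*$ and the twenty values $\hat\kappa$ returned
by the source.

With probability $1-o(1)$ we have $\hat c>c/2$. Suppose that
$\hat c\ge10^4c$. The set $A$ together with the trial tree for $\kappa^*$
connects $G$, so it contains an edge crossing $S$. That edge lies in a set
$F_i$ with $\hat\kappa\ge10^4c$, in a sample $Z_i$, or in a trial forest
with $\kappa\ge10^4c$. The probability of this is at most
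\[
1.01\,(20\cdot2.25+20\cdot2+2\cdot2.1)/10^4<0.01 .
\]
If $c/2<\hat c<10^4c$, then one of the \emph{candidates}
$\lceil2\hat c\cdot0.995^g\rceil$, for $g=0,\dots,2000$, lies in
$[0.99c,c]$. Let $\kappa$ be a uniformly random candidate. Compute a fresh
forest $B=\Grow(H,\kappa,2L)$, and let $T$ be a spanning tree of $A\cup B$
if there is one.

Consider the experiment in which $\kappa$ is instead the first candidate
in $[0.99c,c]$, or $c$ if there is none. An edge can belong to $B$ only if
it lies between classes of $P$, and then it does so with probability at
most $2.1w_e/(0.99c)$. Together with Lemma~\ref{lem:shrink}(1), this gives
\[
\Pr[e\in A\cup B]\le\frac{2.3\,w_e}{c}\left(1+\frac1{20}\right).
\]
The expected number of edges of $A\cup B$ crossing $S$ is thus at most
$2.44$. So there are at most two with probability at least $0.18$. After
subtracting the failure probabilities above, we find that with probability
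at least $0.1$ there is a suitable candidate, $A\cup B$ is connected, and
$S$ $2$-respects $T$. The real algorithm picks that candidate with
probability at least $1/2001$. This proves Lemma~\ref{lem:tree}.

\section{From a Tree to an Order}\label{sec:order}

We do not search the $2$-respecting cuts directly. We first give up
another constant factor in the success probability, in exchange for a
simpler search problem. The construction combines parity correction, as in
Christofides' heuristic~\cite{Chr76}, with the use of random cycles to
recognize two-edge cuts~\cite{PT11}.

\begin{lemma}\label{lem:order}
Let $S$, $T$ and $\kappa$ satisfy the conclusion of Lemma~\ref{lem:tree}.
In $O(\log n)$ time and $O(m)$ work we can find an order of the vertices
that $S$ respects with probability at least $0.07$.
\end{lemma}
\begin{proof}
Put each edge of $G$ in a set $R$ independently with probability
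$p_e=\min(1/2,w_e/(4\kappa))$. For a tree edge $f$, let $D_f$ be the set
of edges of $G$ that join the two parts of $T-f$. Form a multigraph from
$T$, a copy of $R$, and a further copy of each tree edge $f$ for which
$|R\cap D_f|$ is even. These parities are subtree sums of the degrees in
$R$. In the multigraph an even number of edges leaves every subtree, so
every vertex has even degree.

Find an Euler tour by the method of~\cite{AV84}: pair the edges at each
vertex, find the resulting closed trails, and splice them along a spanning
tree of the incidence graph of trails and vertices. This takes a constant
number of operations from (P1). Order the vertices by their first
appearance on the tour. If the tour crosses $S$ only twice, then $S$
respects this order.

With probability at least $1-1.01/(4\cdot0.99)>0.7$, no edge of $R$
crosses $S$. Condition on this. If just one tree edge crosses $S$, it is
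doubled, and we are done. Otherwise two tree edges $f$ and $g$ cross $S$,
and the edges crossing $S$ form the symmetric difference of $D_f$ and
$D_g$. Both of these sets are cuts, so
\[
w(D_f\cap D_g)\ge(2c-1.01c)/2>0.49c .
\]
The conditioning does not affect the edges of $D_f\cap D_g$. So $R$
contains an odd number of them with probability
\[
\frac12\Bigl(1-\prod_{e\in D_f\cap D_g}(1-2p_e)\Bigr)
\ge\frac{1-e^{-0.24}}2>0.1 .
\]
In this case neither $f$ nor $g$ is doubled, and the tour crosses $S$
twice.
\end{proof}

\section{Minimum Cuts that Respect an Order}\label{sec:interval}

We now return to the original weights and prove the following.

\begin{lemma}\label{lem:interval}
The smallest cut that respects a given order can be found in $O(\log n)$
time and $O(m)$ work.
\end{lemma}

The values of these cuts form a Monge matrix, as in~\cite{MN20}. Optimal
parallel algorithms for searching such matrices are known~\cite{RV94,TM26},
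but they charge unit cost for reading an entry. Our entries are
two-dimensional range sums, so we need a different search.

\subsection{A matrix of cut values}

\begin{definition}
A \emph{point matrix} is given by a number $\alpha_i$ for each column $i$,
a number $\beta_j$ for each row $j$, and points $p=(x_p,y_p)$ with weights
$w_p\ge0$. Its entries are
\[
M(i,j)=\alpha_i+\beta_j-\sum_{p:\ x_p\ge i,\ y_p\le j}w_p .
\]
It is \emph{proper} if it is square, $x_p<y_p$ for every point, and each
row and each column holds $\log^{O(1)}n$ points. Its \emph{optimum} is the
least entry $M(i,j)$ with $i<j$.
\end{definition}

Following the given order, assign to each vertex consecutive positions:
one for each incident edge and one dummy. Pad with dummies to a power of
two, $N=O(m)$. An edge whose ends have positions $x<y$ becomes a point
$(x,y)$ of twice its weight. Let $\beta_j$ be the total weight of the edge
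ends at positions up to $j$, and let $-\alpha_i$ be the total weight of
those before $i$. For $i<j$, the entry $M(i,j)$ is then the weight of the
edges with exactly one end in $[i,j]$.

Now add a penalty, larger than the total weight of $G$, to each $\beta_j$
for which $j$ is not the last position of a vertex. Add it also to each
$\alpha_i$ for which $i=1$ or $i$ is not the first position of a vertex.
The result is a proper point matrix whose optimum is the cut we want.

We first reduce $N$ by a polylogarithmic factor. We then give a search
that spends polylogarithmic work on each row and column, but only constant
work on each point.

\subsection{Merging rows and columns}

Let $k$ be a power of two with $L/4<k\le L/2$.

\begin{lemma}\label{lem:sweep}
Suppose we are given numbers $z_1,\dots,z_k$ and a sequence of
$J\le\log^{O(1)}n$ operations $(x,y,w)$, with $1\le x\le y\le k$, $w\ge0$,
and $y$ nondecreasing along the sequence. An operation subtracts $w$ from
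$z_1,\dots,z_x$ and then reports $\min(z_1,\dots,z_y)$. All the reports
can be computed in $O(\log n)$ time and $O(k+J)$ work.
\end{lemma}
\begin{proof}
Split the sequence into groups of $k$ operations. One processor finds the
total effect of a group on the $k$ numbers in $O(k)$ time. Prefix sums
over the groups then give the numbers at the start of each group. It
remains to process one group sequentially in $O(k)$ time.

Call $i\le y$ a \emph{record} if $z_i$ is smaller than all earlier
numbers. An index up to $y$ that is not a record never becomes one, since
a subtraction that reaches it also reaches all earlier indices. We store
the records in a bit mask, so that predecessors and successors are found
by table lookup. We also store the differences between consecutive
records, and the value of the last record, which is the number to report.

When $y$ increases, the new numbers have not yet been changed, and we
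compare each with the last record. For a subtraction, find the last record
$i\le x$. If no record follows $i$, we lower the stored value. Otherwise
only the difference that follows $i$ changes. While that difference is not
positive, we delete the next record and merge the adjacent differences,
updating the stored value if the last record is deleted. Each index is
inserted and deleted at most once.
\end{proof}

\begin{lemma}\label{lem:merge}
Finding the optimum of a proper point matrix with $N=O(m)$ rows and $O(m)$
points reduces, in $O(\log n)$ time and $O(m)$ work, to the same problem
with $N/k$ rows and at most four times as many points.
\end{lemma}
\begin{proof}
Divide the rows and the columns into blocks of $k$. Group the points by
column block, and sort each group by row using Lemma~\ref{lem:sums}(2).

First consider entries with $i<j$ in the same block. Only points with both
coordinates in that block affect them. Start with $z_i=\alpha_i$. For each
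successive row $j$ of the block after the first, perform the operation
$(x_p,j-1,w_p)$ for each such point in row $j$, or one operation of weight
zero if there is none. The last report for row $j$, plus $\beta_j$, is the
least of these entries in the row. So Lemma~\ref{lem:sweep} handles this
case.

For the other entries, we show that the matrix of block minima is again a
point matrix. Consider column block $a$. Start with $z_i=\alpha_i$ for the
columns of the block, and let $\alpha_a'$ be the least of these numbers.
Take the points of the block in order of their rows, and for each point
$p$ subtract $w_p$ from the $z_i$ with $i\le x_p$. This lowers the minimum
by some $\delta_p\in[0,w_p]$, and Lemma~\ref{lem:sweep} gives all the
$\delta_p$. Points in earlier blocks affect no column of block $a$, and
points in later blocks affect all its columns equally. Hence
\[
\min_{i\text{ in block }a}M(i,j)=\alpha_a'+\beta_j
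 -\sum_{\substack{p\text{ in block }a\\ y_p\le j}}\delta_p
 -\sum_{\substack{p\text{ in a later block}\\ y_p\le j}}w_p .
\]
This is the point matrix in which a point $p$ of block $a$ is replaced by
$(a,y_p)$ with weight $\delta_p$ and $(a-1,y_p)$ with weight
$w_p-\delta_p$. Points that fall outside the matrix are dropped.

Reversing both orders exchanges the roles of rows and columns, so we can
merge the row blocks in the same way. This moves a point of row block $b$
to rows $b$ and $b+1$. The resulting points therefore have $x\le y$. For
$i<j$, the coefficient of the weight of a point $(x,x)$ in the sum is
$[i\le x]+[x\le j]-1$, where brackets denote indicators. So prefix sums
let us absorb these points into the $\alpha_i$ and $\beta_j$. The new
matrix is proper, and its optimum is the least old entry with $i<j$ in
different blocks.

To recover the position of that entry, we evaluate the $k^2$ entries of
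the optimal pair of blocks. One of them takes $O(m)$ work. Adjacent
entries differ by a sum over a single row or column, so the others take
polylogarithmic work.
\end{proof}

\subsection{Searching a square}

After seven applications of Lemma~\ref{lem:merge}, we have $N=O(m/L^7)$
and $O(m)$ points. Sort the points of each column by row, and those of
each row by column, and store prefix sums of their weights. The difference
between two adjacent entries is now one binary search. So if one entry is
known on a path of $s$ adjacent entries, we can find them all in
$O(\log s+\log L)$ time and $O(s\log L)$ work. We call this a \emph{walk}.

Say that column $i$ \emph{beats} column $i'$ in a row if its entry is
smaller, with ties going to the smaller index. For $i<i'$, the difference
$M(i,j)-M(i',j)$ is nonincreasing in $j$. This gives the Monge property:
\begin{equation}\label{eq:monge}
\text{if $i<i'$ and $i$ beats $i'$ in some row, it does so in all later rows.}
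\end{equation}
In particular, the best column of any fixed set moves only to the left as
the row increases.

The entries with $i<j$ can be partitioned into squares. Take the square
with $i\le N/2<j$, and recurse on the two triangles that remain. The sides
are powers of two and sum to $O(NL)$. Each square contains an entry of the
form $M(i,i+1)$, which depends only on points in column $i$ and so is easy
to compute. We repeatedly replace each square by smaller ones that contain
its minimum, always knowing one entry of each.

Let $Q$ be a square of side $s\ge8$, and let
$R=2^{\lfloor(\log_2s)/3\rfloor}$. Divide $Q$ into $R\times R$ equal
\emph{tiles}, and call each horizontal strip of tiles a \emph{band}. Let
$j_b$ be the last row of band $b$, and let $j_0$ be the row just before
$Q$. We call $j_0,\dots,j_R$ the \emph{marked} rows.

\paragraph{Evaluating chosen columns.}
In each column, cut the sorted list of points inside $Q$ into
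\emph{chunks} of $L$ points, the last possibly shorter. A chunk within a
single band becomes one \emph{item}, whose weight we read from the prefix
sums. Each point of any other chunk is an item by itself. Let $g(Q)$ be
the number of items.

Given a set $C$ of columns of $Q$, we can evaluate their entries in all
marked rows as follows. Let $i^*$ be the column just after $Q$. A walk
gives the entries that we need in row $j_0$ and column $i^*$, and
\[
M(i,j_b)=M(i,j_0)+M(i^*,j_b)-M(i^*,j_0)
 -\sum_{p\text{ in }Q:\ x_p\ge i,\ y_p\le j_b}w_p .
\]
Give each item a key consisting of its band and the nearest column of $C$
at or before it, ignoring items that precede all of $C$. Add up the
weights for each key by Lemma~\ref{lem:sums}(1). Prefix sums in both
directions of the resulting $R\times|C|$ array give all the sums above.
The time is $O(\log s)+\tau$ and the work is $O(sL+R|C|+g(Q))$.

\paragraph{The best column in each marked row.}
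We use random columns to eliminate the others, an idea also found
in~\cite{RV94}. Put the first column of $Q$ in $C_1$, and each other
column independently with probability $1/R$. Evaluate $C_1$, and let
$\sigma_b$ be its best column in row $j_b$. Then
$\sigma_0\ge\dots\ge\sigma_R$. Call a column of $Q$ a \emph{contender} if
it beats $\sigma_b$ in row $j_b$ for some $b$. In one row, the expected
number of columns that beat all of $C_1$ is at most $R$. So the expected
number of contenders is $O(R^2)$.

Suppose that a contender $i$ satisfies $\sigma_b>i>\sigma_{b+1}$, and that
it beats all of $C_1$ in row $j_{b'}$. If $b'\le b$, then by
\eqref{eq:monge} it beats $\sigma_b$ in row $j_b$. If $b'\ge b+1$, then by
\eqref{eq:monge} it beats $\sigma_{b+1}$ in row $j_{b+1}$. In the same
way, a contender $i>\sigma_0$ wins in row $j_0$, and a contender
$i<\sigma_R$ wins in row $j_R$. So it is enough to examine each row $j_b$
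between columns $\sigma_{b+1}$ and $\sigma_{b-1}$, where $\sigma_{R+1}$
and $\sigma_{-1}$ are the first and last columns of $Q$. These stretches
have total length $O(s)$, and each contains the known entry
$M(\sigma_b,j_b)$. Walks therefore find all the contenders.

Let $C_2$ consist of the contenders, the columns $\sigma_b$, and the first
column of each tile. Evaluate $C_2$. This gives the best column $o_b$ of
all of $Q$ in each row $j_b$, and one entry of every tile. Since
$R^3\le s$, both $R|C_1|$ and $R|C_2|$ have expectation $O(s)$.

\paragraph{The smaller squares.}
By \eqref{eq:monge}, the best column in any row of band $b$ lies between
$o_b$ and $o_{b-1}$. We \emph{keep} the tiles of band $b$ that meet this
range of columns. At most $2R$ tiles are kept in all. They contain the
minimum of $Q$, and their sides sum to at most $2s$.

\subsection{The cost of the search}

We process all current squares simultaneously, in phases. A square of side
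less than $8$ is evaluated completely by a walk and set aside. At the end
we take the least entry in these squares.

A phase multiplies the logarithm of each side by at most $5/6$. So there
are at most $4\log_2L+O(1)$ phases, and phase $i$ takes time
$O((5/6)^iL)+\tau$. The total time is $O(\log n)$.

The sum of the sides at most doubles in a phase, so its total over all
phases is $O(NL^5)$. The terms $O(sL)$ thus contribute $O(NL^6)=O(m)$
work. It remains to bound the sum of the $g(Q)$. There are three kinds of
items.
\begin{itemize}
\item \emph{Chunks.} The squares of a phase are disjoint, so a phase has
  $O(m/L)$ full chunks. Each column of a square has at most one other
  chunk.
\item \emph{Single points in kept tiles.} The chunk of such a point
  crosses the top or the bottom of the tile. Each column of the tile has
  at most two such chunks. So a square of side $s$ has $O(sL)$ of these
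  points.
\item \emph{Single points in other tiles.} Such a point lies in no later
  square. So there are $O(m)$ of these over all phases.
\end{itemize}
Each kind contributes $O(m)$ in total. This proves
Lemma~\ref{lem:interval}.

\subsection{Proof of the main theorem}\label{sec:finish}

Fix a minimum cut $S$ of $G$. Let $\omega$ be the least weight in a
maximum spanning tree, so that $\omega\le c\le m\omega$. Define
\[
w_e'=\left\lceil m^2\min(w_e,m\omega)/\omega\right\rceil .
\]
These weights are at most $m^3$. Under them, every cut has value at least
$m^2c/\omega\ge m^2$, and $S$ has value at most $m^2c/\omega+m$. So the
assumptions of Section~\ref{sec:local} hold, and the value of $S$ is
within a factor $1.01$ of the minimum.

Apply Lemmas~\ref{lem:tree} and~\ref{lem:order} with the weights $w'$, and
then Lemma~\ref{lem:interval} with the original weights. With probability
at least some absolute constant $p_0>0$, the cut $S$ respects the order,
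and the cut that we find is a minimum cut.

We abandon a run if it cannot continue, or if its time or work exceeds a
large constant multiple of the stated bounds. By Markov's inequality, this
leaves a success probability of at least $p_0/2$. Perform
$O(\log(1/\delta))$ independent runs in parallel, compute the value of
each cut found, and return the smallest. (If every run is abandoned,
return any cut.) This proves Theorem~\ref{thm:main}.

\section{Conclusion}

With bounded error, the minimum cut problem can be solved in linear work
and logarithmic time. We have made no attempt to control the constants,
which are very large. Several questions remain.
\begin{itemize}
\item Can linear work be achieved with high probability, or
  deterministically, even in polylogarithmic time? By
  Lemma~\ref{lem:interval}, the main task is to find a constant number of
  orders, one of which a minimum cut almost surely respects. Our
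  construction errs with constant probability in its very first steps.
\item Can concurrent writes be avoided? They are essential to the
  constant-time rounds of \Grow\ and to the subroutines (P2).
\item Can a representation of all minimum cuts be built within the same
  bounds?
\end{itemize}

\end{document}
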